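\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RRR}{\mathcal{R}}
\newcommand{\ZZZ}{\mathcal{Z}}
\newcommand{\CCC}{\mathcal{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\kk}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\La}{\Lambda}
\newcommand{\pa}{\partial}
\newcommand{\ol}{\overline}

\begin{document}

\title{Growth of Sobolev norms in the cubic defocusing nonlinear Schr\"odinger equation with an arbitrary multiplicative potential}
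\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $s>1$ and let $V$ be any smooth real function on the two torus. We prove that the cubic defocusing nonlinear Schr\"odinger equation with the multiplicative potential $V$ has smooth solutions whose $H^s$ norm is arbitrarily small at time zero and arbitrarily large at a later time. This was known for $V=0$ \cite{CKSTT} and for convolution potentials \cite{Guardia}, where the multiplicative case was left open. We make no smallness, genericity or resonance assumption on $V$. A multiplicative potential detunes the resonances behind the known mechanisms by much more than the size of the nonlinearity. We restore them exactly by exciting finitely many auxiliary modes, and we prove that these modes are stable throughout the transfer of energy.
\end{abstract}

\section{Introduction}
This paper is concerned with the transfer of energy to high Fourier modes in the equation
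\begin{equation}\label{NLS}
\left\{\begin{aligned}
&i\pa_t u=-\Delta u+V(x)\,u+|u|^2u,\\
&u(0,x)=u_0(x),
\end{aligned}\right.
\end{equation}
where $x\in\TT^2=\RR^2/(2\pi\ZZ)^2$ and $V\in C^\infty(\TT^2,\RR)$ does not depend on time. Smooth data give global smooth solutions, by the argument of \cite{BrezisG}. Adding a constant to $V$ only multiplies the solutions by a phase, so we assume that $V$ has zero mean.

Expand $u=\sum u_ne^{in\cdot x}$ and $V=\sum V_ke^{ik\cdot x}$. Then \eqref{NLS} is the Hamiltonian system $\dot u=X_\HH(u)$, where $(X_\HH)_n=-i\pa_{\ol{u_n}}\HH$ and $\HH=\DD+\VV+\GG$ with
\[
\DD=\sum_n|n|^2|u_n|^2,\qquad \VV=\sum_{n,m}V_{m-n}u_n\ol{u_m},\qquad
\GG=\frac12\sum_{n_1+n_2=m_1+m_2}u_{n_1}u_{n_2}\ol{u_{m_1}}\,\ol{u_{m_2}}.
\]
We use the norms $\|u\|_{H^s}^2=\sum\langle n\rangle^{2s}|u_n|^2$, with $\langle n\rangle=(1+|n|^2)^{1/2}$. Conservation of $\HH$ and of the mass $\sum|u_n|^2$ bounds the $H^1$ norm. A large increase of an $H^s$ norm with $s>1$ therefore means that the solution develops small scales.

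Such an increase is at most polynomial in time when $V=0$ \cite{Bourgain96,Staffilani,PTV}. Bourgain \cite{Bourgain00} asked whether it takes place, and whether it can be unbounded. Kuksin \cite{Kuksin} obtained large growth for large data. For small data, the basic result is due to Colliander, Keel, Staffilani, Takaoka and Tao.

\begin{theorem}[\cite{CKSTT}]\label{thm:Iteam}
Let $V=0$. For all $s>1$ and $\mu,\CCC>0$, equation \eqref{NLS} has a smooth solution with $\|u(0)\|_{H^s}\le\mu$ and $\|u(T)\|_{H^s}\ge\CCC$ for some $T>0$.
\end{theorem}

Guardia and Kaloshin \cite{GK} estimated the time $T$. The theorem has been extended to other nonlinearities \cite{HP,GHP} and to certain irrational tori \cite{GG}. Related instabilities near plane waves and finite gap tori appear in \cite{Hani,GHHMP}. Unbounded orbits were found on $\RR\times\TT^2$ in \cite{HPTV}. In a recent preprint, Chen \cite{Chen} answers Bourgain's question on $\TT^2$ itself: for $V=0$ and each $s>1$ there are small $H^s$ data whose $H^s$ norm tends to infinity. There are also constructions in which a time dependent potential is designed to produce growth for the linear equation \cite{Bourgain99,Chabert}.

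The equation with $V=0$ is very special. All its linear frequencies are integers, it is translation invariant, and it contains the integrable one dimensional equation as a subsystem. Guardia \cite{Guardia} raised the question of whether the instability survives a change of the equation, and studied convolution potentials $W\ast u$. With the improvement of Giuliani, the result is as follows.

\begin{theorem}[\cite{Guardia,Giuliani}]\label{thm:conv}
Theorem \ref{thm:Iteam} remains true if one adds to the equation a term $W\ast u$, where $W$ has real Fourier coefficients and $W\in H^{s_0}(\TT^2)$ with $s_0>2s$.
\end{theorem}

Convolution potentials are a simplified model of multiplicative ones, and the problem for the latter is left open in the introduction of \cite{Guardia}. We know of no earlier analogue of Theorem \ref{thm:Iteam} for any non-constant $V$. Our main results settle the problem for all smooth potentials.

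\begin{theorem}\label{thm:main}
Let $V\in C^\infty(\TT^2,\RR)$ and $s>1$. For all $\mu,\CCC>0$ there are a smooth global solution $u$ of \eqref{NLS} and a time $T>0$ such that
\[
\|u(0)\|_{H^s}\le\mu\qquad\text{and}\qquad\|u(T)\|_{H^s}\ge\CCC .
\]
\end{theorem}

For a fixed amplification factor, the time is polynomial in the size of the data.

\begin{theorem}\label{thm:time}
Given $s>1$ and $\KK>1$, there is $c_0=c_0(s,\KK)$ with the following property. For every $V\in C^\infty(\TT^2,\RR)$ there is $C>0$ such that, for every $\mu\in(0,1]$, equation \eqref{NLS} has a smooth global solution satisfying
\[
\|u(0)\|_{H^s}\le\mu,\qquad\|u(T)\|_{H^s}\ge\KK\mu\qquad\text{for some }\ 0<T\le C\mu^{-c_0}.
\]
\end{theorem}

\begin{remark}
The growth obtained here is arbitrarily large but finite. Whether \eqref{NLS} has an unbounded orbit for every $V$ remains open. We also do not estimate the dependence of $c_0$ and $C$ on $\KK$.
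\end{remark}

In the language of dynamical systems, no smooth potential makes the elliptic point $u=0$ Lyapunov stable in $H^s$. Theorem \ref{thm:time} adds that, at fixed $s$, no potential makes it stable for times longer than all powers of $1/\mu$. This can be compared with Birkhoff normal form results such as \cite{BambusiG}. For typical convolution potentials they give stability up to time $\mu^{-N}$, provided $s$ is large in terms of $N$.

Let us explain why the method of Theorem \ref{thm:conv} does not apply. A mode $n$ of a solution of moderate $H^s$ norm has amplitude $\OO(|n|^{-s})$. Hence modes of size $|n|$ exchange energy at a rate $\OO(|n|^{-2s})$. The condition $s_0>2s$ makes the change of the frequencies negligible compared with this rate. In contrast, for typical large $n$ the operator $-\Delta+V$ has an eigenvalue close to $|n|^2$ \cite{FKT}, and second order perturbation theory gives for it
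\begin{equation}\label{eq:heur}
|n|^2+\sum_{k\ne0}|V_k|^2\frac{|k|^2}{(2n\cdot k)^2}+\cdots .
\end{equation}
The correction has order at least $|n|^{-2}$, however smooth $V\neq 0$ is. For every $s>1$ it dominates the nonlinear interaction, and going to higher modes makes matters worse. Corrections of this size are singled out in \cite{Giuliani} as the limit of that method. Chen \cite{Chen} deals with similar corrections, created by a background solution, by matching them with harmonics of one dimensional finite gap solutions. A general $V$ destroys these solutions, and it also destroys conservation of momentum.

Our approach is to use the effect \eqref{eq:heur} itself. We add to the solution finitely many \emph{tuning modes} $p_0,\dots,p_J$, much lower than the modes that carry the cascade. The modes $p_0$ and $p_j$ create in $|u|^2$ a small wave with wave vector $k=p_j-p_0$, which acts as an additional potential. We place one mode $n$ of the cascade almost orthogonally to $k$. The small denominator $n\cdot k$ in \eqref{eq:heur} then allows us to move the frequency of $n$, and essentially of no other cascade mode, by varying the amplitude of $p_j$. In this way all the resonances needed for the cascade are restored exactly.

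The price is that the tuning modes must stay coherent for a time much longer than their own nonlinear time scale. They could be destroyed by parametric instabilities, which we cannot exclude by passing to an invariant sublattice. We show by a counting argument that the modes can be placed so that all the relevant instabilities occur in isolated $2\times2$ blocks. One remaining free parameter makes all these blocks elliptic.

Several ingredients have a history. The cascade is that of \cite{CKSTT}. Amplitudes are used as parameters in KAM theory \cite{KP} and, to match frequency shifts, in \cite{Chen}. Generic choices of the excited modes appear in \cite{GXY,PP}, and for the sets of \cite{CKSTT} in \cite{HP,GHP}. The normal form is of a standard type, compare \cite{BambusiG,FaouG}.

Section \ref{sec:proof} deduces Theorems \ref{thm:main} and \ref{thm:time} from four statements, which are proved in Sections \ref{sec:NF}--\ref{sec:approx}.

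\section{Proof of Theorems \ref{thm:main} and \ref{thm:time}}\label{sec:proof}
Theorem \ref{thm:main} follows from Theorem \ref{thm:time}: assume $\mu\le1<\CCC$ and take $\KK=\CCC/\mu$. From now on $s$, $\KK$ and $V$ are fixed. We identify $\RR^2$ with $\CC$. For a multi-index, $|\cdot|$ is the $\ell^1$ norm, and $e_n$ denotes a vector of the standard basis.

We begin with the finite dimensional cascade.

\begin{theorem}[{\cite[Propositions 2.1 and 2.2]{CKSTT}}]\label{thm:toy}
There are a finite set $\Sigma\subset\ZZ^2$, divided into disjoint generations $\Sigma_1,\dots,\Sigma_N$, and a collection of non-degenerate rectangles, called nuclear families, with the following properties.
\begin{itemize}
\item[(i)] Each family has two opposite vertices (the parents, who are spouses) in some $\Sigma_g$, and the other two (the children, who are siblings) in $\Sigma_{g+1}$.
\item[(ii)] A point of $\Sigma_g$ is a parent in exactly one family if $g<N$, and a child in exactly one family if $g>1$.
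\item[(iii)] Three distinct points of $\Sigma$ that form a right angle belong to a common family.
\item[(iv)] The system for $w\in\CC^\Sigma$
\begin{equation}\label{eq:model}
i\dot w_\sigma=\big(2\|w\|_{\ell^2}^2-|w_\sigma|^2\big)w_\sigma
+2w_{\mathrm{child}_1}w_{\mathrm{child}_2}\ol{w_{\mathrm{spouse}}}
+2w_{\mathrm{parent}_1}w_{\mathrm{parent}_2}\ol{w_{\mathrm{sibling}}},
\end{equation}
in which terms with missing relatives are omitted, has a solution such that, for some $T_0>0$,
\begin{equation}\label{eq:growth}
\sum_{\sigma\in\Sigma}|\sigma|^{2s}|w_\sigma(0)|^2<1,\qquad
\sum_{\sigma\in\Sigma}|\sigma|^{2s}|w_\sigma(T_0)|^2>100\KK^2 .
\end{equation}
\end{itemize}
\end{theorem}

The system in \cite{CKSTT} differs from \eqref{eq:model} by complex conjugation and a gauge transformation. The normalization \eqref{eq:growth} is reached by the scaling $w\mapsto\lambda w(\lambda^2t)$.

Put $J=|\Sigma|/2$. All our scales are powers of one large parameter $\kk\ge1/\mu$. Let $A$ be a large constant depending only on $s$ and $\Sigma$, and set
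\begin{equation}\label{eq:scales}
\begin{gathered}
G=L_{-1}=\kk^{10J+s+10},\qquad L_j=L_{j-1}^A\quad(0\le j\le J),\\
\beta=L_J^{-A},\qquad\theta=\beta^A,\qquad M=L_{J+1}=\theta^{-A},\qquad r=\tfrac14\mu M^{-s}.
\end{gathered}
\end{equation}
The tuning modes will have sizes $L_0,\dots,L_J$ and amplitudes $\OO(\beta)$. The cascade modes will have size $M$ and amplitude $\OO(r)$, and $\theta$ will be a small angle. Note that $r\le1/M$. Having chosen $A$, we fix an integer $K$ such that
\[
G^{-K}\le r^{40}\qquad\text{for all }\kk\ge4,\ \ \kk^{-1}\le\mu\le1 .
\]
The constants $c,C$, and those implicit in $\OO(\cdot)$ and $\asymp$, may depend on $s,\KK,V,A,K$, but not on $\kk$ or $\mu$. All statements below hold for $\kk$ larger than such a constant.

The first step is a normal form. To a monomial $v_{n_1}\cdots v_{n_d}\ol{v_{m_1}}\cdots\ol{v_{m_d}}$, of degree $2d$, we associate its \emph{momentum} $\sum n_i-\sum m_i$ and its \emph{divisor} $\sum|n_i|^2-\sum|m_i|^2$. It is \emph{resonant} if its divisor has modulus at most $G$. A \emph{polynomial} $P$ is a sum of such monomials of bounded degree over ordered tuples, with coefficients $P_{\mathbf n,\mathbf m}$ symmetric in the $n_i$ and in the $m_i$. We write $P^{\rm res}$ for its resonant part, and
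\[
[P]=\sum_d\sum_{k\in\ZZ^2}\sup\big\{|P_{\mathbf n,\mathbf m}|:\ \text{degree }2d,\ \text{momentum }k\big\}.
\]
We use the same terms for a map $\Psi$ if $\sum_m\Psi_m(v)\ol{v'_m}$ has this form, with the last factor taken from $v'$. Let $V_\kk=\sum_{|k|\le\kk}V_ke^{ik\cdot x}$, and let $\VV_\kk$, $\HH_\kk$ be the corresponding Hamiltonians.

\begin{theorem}\label{thm:NF}
There are an integer $D=D(K)\ge4$ and a symplectic change of variables $u=\Phi(v)$, defined for $\|v\|_{\ell^1}\le1$, such that
\[
\HH\circ\Phi=\DD+\ZZZ+\RRR .
\]
The maps $\Phi^{\pm1}$ preserve smoothness, and the following holds.
\begin{itemize}
\item[(i)] $\ZZZ$ is a real polynomial. Its monomials are \emph{admissible}, meaning that they are resonant, have degree at most $D$ and have momentum of length at most $D\kk$. Moreover $[\ZZZ-(\VV_\kk+\GG)^{\rm res}]\le C/G$.
\item[(ii)] $\|\Phi(v)-v\|_{\ell^1}\le C/G$, $\ \|\Phi(v)-v\|_{H^s}\le\frac12\|v\|_{H^s}$, and $\ \|X_\RRR(v)\|_{H^2}\le C\kk^2G^{-K}\|v\|_{H^2}$.
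\item[(iii)] There is a polynomial map $\Psi$, of degree at most $D$ and momenta at most $D\kk$, such that $[\Psi-\mathrm{Id}]\le C/G$ and
\[
\big\|d\Psi(v)X_{\DD+\ZZZ}(v)-X_{\HH_\kk}(\Psi(v))\big\|_{\ell^2}\le C\kk^2G^{-K}\sum_n\langle n\rangle^2|v_n| .
\]
\end{itemize}
\end{theorem}

Next we choose the excited modes: a set $S=\{p_0,\dots,p_J\}$ of tuning modes and a copy $\La=\{n_\sigma\}_{\sigma\in\Sigma}$ of $\Sigma$. All other modes are called \emph{normal}. The \emph{type} of a monomial is the vector $\ell\in\ZZ^{S\cup\La}$ whose entry $\ell_n$ is the exponent of $v_n$ minus the exponent of $\ol{v_n}$. Let $\LL\subset\ZZ^\Sigma\simeq\ZZ^\La\subset\ZZ^{S\cup\La}$ be the group generated by the vectors
\[
e_{\mathrm{parent}_1}+e_{\mathrm{parent}_2}-e_{\mathrm{child}_1}-e_{\mathrm{child}_2}
\]
of the nuclear families. An admissible monomial is \emph{strong} if it has exactly two normal factors and at most one factor in $\La$. These are the terms of the linearized normal equation that can act faster than the cascade.

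\begin{theorem}\label{thm:sets}
There are sets $S,\La\subset\ZZ^2$, and $J$ \emph{marked} points $n^{(1)},\dots,n^{(J)}$ of $\La$, with the following properties.
\begin{description}
\item[$1_\La$ \textit{Shape}] $|p_j|\asymp L_j$ and $|n_\sigma|\asymp M$. The $n_\sigma$ are distinct, and the non-degenerate rectangles in $\La$ are exactly the copies of the nuclear families, with the parents at opposite vertices. Each family has exactly one marked parent and one marked child. The inequalities \eqref{eq:growth} hold with $\langle n_\sigma\rangle/M$ in place of $|\sigma|$.
\item[$2_\La$ \textit{Alignment}] For $1\le j\le J$,
\[
\vartheta_j:=\frac{n^{(j)}\cdot(p_j-p_0)}{\theta M\,|p_j-p_0|}\asymp\kk^{-5j}.
\]
Let $n\in\La$ and $\xi=\sum\al_ip_i+k\ne0$, with $\al,k$ integer vectors, $|\al|\le10D$ and $|k|\le10D\kk$. Then $|n\cdot\xi|\ge c\kk^{-2}M$, unless $n=n^{(j)}$ and $\xi\in\ZZ(p_j-p_0)$ for some $j$.
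\item[$3_\La$ \textit{Closure}] Suppose that an admissible monomial has at most $30$ factors in $\La$ and at most one normal factor. Then it has no normal factor, and its type belongs to $\LL$.
\item[$4_\La$ \textit{Isolation}] Let $\PP$ be the set of normal modes $a$ such that some strong monomial has normal part $\ol{v_a}\,\ol{v_b}$. For $a\in\PP$, the mode $b=:a^*$ and the type $\ell=:\ell(a)$ of such a monomial are determined by $a$. Moreover, a strong monomial with normal part $\ol{v_a}\,v_{a'}$, $a\in\PP$, has $a'=a$ and type zero.
\end{description}
\end{theorem}

The frequencies depend on the actions $I_j=|v_{p_j}|^2$ of the tuning modes. Let $h(I)$ be the sum of the terms of $\DD+\ZZZ$ which are products of the $I_j$, and put $\Omega_{p_j}(I)=\pa_{I_j}h$. For $n\notin S$, let $\Omega_n(I)|v_n|^2$ be the sum of the terms of the form $I^\al|v_n|^2$. These polynomials are real. By Theorem \ref{thm:NF}(i), uniformly in $n\in\ZZ^2$ and for small $I$,
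\begin{equation}\label{eq:twist}
\begin{aligned}
\Omega_n(I)&=\Omega_n(0)+2\sum_jI_j-\sum_jI_j\mathbf 1_{n=p_j}+\OO(|I|/G),\\
\Omega_n(0)&=|n|^2+\OO(1/G).
\end{aligned}
\end{equation}
For $a\in\PP$ and $\ell=\ell(a)$, define
\[
\Delta_a(I)=\Omega_a(I)+\Omega_{a^*}(I)-\sum_n\ell_n\Omega_n(I),\qquad d_a=|a|^2+|a^*|^2-\sum_n\ell_n|n|^2 .
\]
The entries of $\ell$ add up to $2$, and at most one factor lies in $\La$. So $\ell_{p_j}\neq0$ for some $j$, and we let $j(a)$ be the least such index.

\begin{theorem}\label{thm:tuning}
There is $I^*$, with $I^*_j\asymp\beta^2\kk^{-10j}$ for $0\le j\le J$, such that:
\begin{itemize}
\item[(i)] $\sum_n\ell_n\Omega_n(I^*)=0$ for every $\ell\in\LL$;
\item[(ii)] for every $a\in\PP$, $|\Delta_a(I^*)|\ge\frac12$ if $d_a\ne0$, and $|\Delta_a(I^*)|\ge c\kk^{-4}I^*_{j(a)}$ if $d_a=0$.
\end{itemize}
\end{theorem}

Part (i) says that the nuclear families are exactly resonant again. Part (ii) gives the stability of the tuning modes, and leads to the approximation result.

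\begin{theorem}\label{thm:approx}
Let $w$ be the solution in Theorem \ref{thm:toy}. Define $v(0)$ by $v_{p_j}(0)=\sqrt{I_j^*}$, $v_{n_\sigma}(0)=rw_\sigma(0)$, and zero on the normal modes. Let $u$ be the solution of \eqref{NLS} with $u(0)=\Phi(v(0))$. Then for $0\le t\le T:=T_0r^{-2}$ we have $u(t)=\Phi(v(t))$ with $\|v(t)\|_{\ell^1}\le C\beta$, and
\[
\big|e^{i\Omega_{n_\sigma}(I^*)t}v_{n_\sigma}(t)-rw_\sigma(r^2t)\big|\le Cr/G\qquad(\sigma\in\Sigma).
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:time}]
Take $\kk=\max(\kk_0,1/\mu)$, with $\kk_0$ a large constant, and let $u$ be the smooth solution of Theorem \ref{thm:approx}. The tuning modes contribute at most $C\beta L_J^s\le\kk^{-2}\le\mu/4$ to $\|v(0)\|_{H^s}$. By $1_\La$, the modes in $\La$ contribute at most $rM^s=\mu/4$. Theorem \ref{thm:NF}(ii) then gives $\|u(0)\|_{H^s}\le\mu$. At the final time, $1_\La$ and Theorem \ref{thm:approx} give
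\[
\|v(T)\|_{H^s}\ge rM^s(10\KK-C/G)\ge2\KK\mu .
\]
Hence $\|u(T)\|_{H^s}\ge\KK\mu$, again by Theorem \ref{thm:NF}(ii). Finally $T=16T_0\mu^{-2}M^{2s}$, and $M$ is a power of $\kk$ whose exponent depends only on $s$ and $\KK$.
\end{proof}

\section{The normal form: proof of Theorem \ref{thm:NF}}\label{sec:NF}
The potential is not small. The small parameter is $1/G$, since we only remove monomials whose divisor exceeds $G$. All polynomials below have degree $\OO(1)$ and momenta $\OO(\kk)$, with constants depending only on $K$. We use two estimates.

The first is
\begin{equation}\label{eq:bracket}
[\{P,P'\}]\le C[P][P'].
\end{equation}
Indeed, a coefficient of the Poisson bracket is a sum over one contracted index. This index is determined by the others once the momentum of the monomial taken from $P$ is fixed, and momenta add. The same argument bounds compositions of polynomial maps, and their derivatives along polynomial vector fields.

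For the second, let $s'\in\{2,s\}$, $\lambda\ge0$, and
\[
\|v\|_*=\|v\|_{\ell^1}+\lambda\big\|(\kk+|n|)^{s'}v_n\big\|_{\ell^2}.
\]
By Young's inequality, $\|v\ast v'\|_*\le C\|v\|_*\|v'\|_*$. The norm depends monotonically on the $|v_n|$, it is invariant under $n\mapsto-n$, and shifts by $\OO(\kk)$ are bounded. The constants do not depend on $\lambda$ or $\kk$. The part of a polynomial map with given degree and momentum is dominated by a shifted convolution product. Consequently a polynomial map $\Psi$ and its derivatives are $\OO([\Psi])$ on the ball $\|v\|_*\le4$. In particular $X_P=\OO([P])$ there.

We construct $\Phi_i$, for $0\le i\le K$, such that
\[
\HH\circ\Phi_i=\DD+\ZZZ_i+P_i+\RRR_i,\qquad[\ZZZ_i]\le C,\quad[P_i]\le CG^{-i},\quad\|X_{\RRR_i}\|_*\le CG^{-K}
\]
on the ball of radius $4-i/K$, where $\ZZZ_i,P_i$ are real polynomials and $\ZZZ_i$ is resonant. We start from $\Phi_0=\mathrm{Id}$, $\ZZZ_0=0$, $P_0=\VV_\kk+\GG$ and $\RRR_0=\VV-\VV_\kk$. The bound on $\RRR_0$ holds because $V$ is smooth and $G^K$ is a fixed power of $\kk$.

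At step $i$, dividing by the divisors gives a real polynomial $\chi$ with $\{\DD,\chi\}=P_i^{\rm res}-P_i$ and $[\chi]\le CG^{-i-1}$. For $|t|\le1$, its flow $\phi^t$ is $\OO(1/G)$-close to the identity in the $C^1$ sense. Write $\mathrm{ad}\,F=\{F,\chi\}$ for the derivative along this flow, and put $H_i=\DD+\ZZZ_i+P_i$. Taylor's formula gives the next step, with $\Phi_{i+1}=\Phi_i\circ\phi^1$, $\ZZZ_{i+1}=\ZZZ_i+P_i^{\rm res}$ and
\begin{align*}
P_{i+1}&=\mathrm{ad}(\ZZZ_i+P_i)+\sum_{l=2}^K\frac{\mathrm{ad}^lH_i}{l!},\\
\RRR_{i+1}&=\RRR_i\circ\phi^1+\int_0^1\frac{(1-t)^K}{K!}(\mathrm{ad}^{K+1}H_i)\circ\phi^t\,dt .
\end{align*}
Here \eqref{eq:bracket} yields $[P_{i+1}]\le CG^{-i-1}$ and $[\mathrm{ad}^{K+1}H_i]\le CG^{-K}$. The bound on $\RRR_{i+1}$ follows from $X_{F\circ\phi^t}=(d\phi^t)^{-1}X_F\circ\phi^t$.

Set $\Phi=\Phi_K$, $\ZZZ=\ZZZ_K$ and $\RRR=P_K+\RRR_K$. Then (i) holds. Given $v\neq0$ with $\|v\|_{\ell^1}\le1$, choose $\lambda$ so that the second term of $\|v\|_*$ equals $1$. A bound $\|F(v)\|_*\le\eps$ then implies $\|F(v)\|_{H^{s'}}\le C\eps\kk^{s'}\|v\|_{H^{s'}}$, which gives (ii). For any $s'\geq0$, the norm $\|X_\chi(v)\|_{H^{s'}}$ is at most linear in $\|v\|_{H^{s'}}$ on bounded sets of $\ell^1$. So the flows preserve smoothness.

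To prove (iii), replace each $\phi^1$ by the Taylor polynomial of order $K$ of $t\mapsto\phi^t$, evaluated at $t=1$. Let $\Psi$ be the composition of these polynomial maps. Then $[\Psi-\mathrm{Id}]\le C/G$, and $\Phi-\Psi$ and its derivative are $\OO(G^{-K})$ in the norms $\|\cdot\|_*$. Since $d\Phi\,X_{\DD+\ZZZ+\RRR}=X_\HH\circ\Phi$, the expression in (iii) equals
\[
d(\Psi-\Phi)X_{\DD+\ZZZ}-d\Phi\,X_\RRR+\big(X_\HH\circ\Phi-X_{\HH_\kk}\circ\Psi\big).
\]
The first two terms satisfy the required bound in $\ell^1$. The $\ell^2$ norm of the last is at most $C\|\Phi(v)-\Psi(v)\|_{H^2}+\|V-V_\kk\|_{L^\infty}\|\Phi(v)\|_{\ell^2}$, which satisfies it as well. \qed

\section{Construction of the sets $S$ and $\La$: proof of Theorem \ref{thm:sets}}\label{sec:sets}
We first deform $\Sigma$ into a generic real configuration. Then we choose the tuning modes one at a time. Finally we place a large copy of the configuration in the lattice.

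\subsection{A generic realization of $\Sigma$}
Within a generation, spouses form a perfect matching, and so do siblings (whenever they are defined). The union of two matchings is a bipartite graph. We can therefore mark half of the points of $\Sigma$, say $\sigma_1,\dots,\sigma_J$, so that each family has exactly one marked parent and one marked child.

Choose points $x_\sigma\in\CC$ for $\sigma\in\Sigma_1$, and a unit complex number $\zeta$ for each family. Define the other $x_\sigma$ recursively: if the parents are at $y\pm d$, put the marked child at $y+\zeta d$ and the other child at $y-\zeta d$. We call the result a \emph{realization}. Realizations are parametrized by a connected real analytic manifold, on which translations, rotations and dilations act. The set $\Sigma$ itself is a realization.

For $\ell\in\LL$, the sums $\sum\ell_\sigma$, $\sum\ell_\sigma x_\sigma$ and $\sum\ell_\sigma|x_\sigma|^2$ vanish. For $\ell\in\ZZ^\Sigma$, put
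\[
F_\ell(x)=\Big|\sum\ell_\sigma x_\sigma\Big|^2-\sum\ell_\sigma|x_\sigma|^2 .
\]

\begin{lemma}\label{lem:generic}
There is a realization $x^*$, independent of $\kk$, such that:
\begin{itemize}
\item[(a)] the $x^*_\sigma$ are nonzero and pairwise non-parallel, three of them form a right angle only if they belong to a family, and \eqref{eq:growth} holds with $|x_\sigma^*|$ in place of $|\sigma|$;
\item[(b)] if $|\ell|\le30$ and $F_\ell(x^*)=0$, then $\ell\in\LL$ or $\ell\in e_\sigma+\LL$ for some $\sigma$;
\item[(c)] the map $x\mapsto(\arg x_{\sigma_j})_{1\le j\le J}$ is a submersion at $x^*$;
\item[(d)] $|x^*_\sigma\cdot k|\ge c|k|^{-2}$ for all $\sigma$ and all $k\in\ZZ^2\setminus\{0\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $B$ consist of $\Sigma_1$ and the marked children. Modulo $\LL$, every $\ell$ is supported in $B$. Each $x_\sigma$ with $\sigma\in B$ depends on a parameter on which the other points of $B$ of the same or earlier generations do not depend. Hence these functions are linearly independent, and
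\begin{equation}\label{eq:indep}
\sum\ell_\sigma x_\sigma\equiv0\quad\Longleftrightarrow\quad\ell\in\LL .
\end{equation}

Suppose that $F_\ell\equiv0$, with $\ell\ne0$ supported in $B$. Take $\sigma$ in the support, of the latest generation. Write $\ell=te_\sigma+\ell'$ with $t=\ell_\sigma$, and $X=\sum\ell'_{\sigma'}x_{\sigma'}$.

If $\sigma\in\Sigma_1$, the part of $F_\ell$ that depends on $x_\sigma$ is $(t^2-t)|x_\sigma|^2+2t\,x_\sigma\cdot X$. So $t=1$ and $X\equiv0$, that is, $\ell=e_\sigma$.

Otherwise $x_\sigma=y+\zeta d$, and the part of $F_\ell$ that depends on $\zeta$ is $2t\,(\zeta d)\cdot((t-1)y+X)$. Since $d\not\equiv0$, we get $X\equiv(1-t)y$. By \eqref{eq:indep}, $2\ell'$ is congruent modulo $\LL$ to $(1-t)(e_{\mathrm{parent}_1}+e_{\mathrm{parent}_2})$. Therefore
\[
F_\ell=|y+t\zeta d|^2-t|y+\zeta d|^2-(1-t)(|y|^2+|d|^2)=(t^2-1)|d|^2 .
\]
Thus $t=\pm1$, and $\sum\ell_{\sigma'}x_{\sigma'}=y\pm\zeta d$ is one of the two children. By \eqref{eq:indep}, $\ell$ is congruent to a basis vector. This shows that (b) fails only on the zero sets of finitely many nontrivial analytic functions.

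The same is true of the first two conditions in (a), as one sees by translating $\Sigma$. For (c), differentiate with respect to the arguments of the marked points of $\Sigma_1$ and of the numbers $\zeta$. The Jacobian matrix is triangular, with diagonal entries $1$ or $x_\sigma\cdot(\zeta d)/|x_\sigma|^2$. Translations show that these do not vanish identically.

The remaining conditions in (a) hold at $\Sigma$ and are open. So some realization near $\Sigma$ satisfies (a)--(c). Rotations preserve these properties, and almost every rotation gives (d).
\end{proof}

\subsection{Adding one mode}
A \emph{chain} is a set $\{p_0,\dots,p_j\}\subset\ZZ^2$, with $-1\le j\le J+1$, such that $C_0^{-1}L_i\le|p_i|\le C_0L_i$ and
\begin{equation}\label{eq:dioph}
|p_i\cdot\xi|\ge L_i^{3/4}\qquad\text{for all }\xi\in\ZZ^2\text{ with }0<|\xi|\le L_{i-1}^3 .
\end{equation}
Here $C_0>2$ is fixed so that $2C_0^{-1}<|x^*_\sigma|<C_0/2$ for all $\sigma$. A pair $(m,E)\in\ZZ^2\times\ZZ$ is a \emph{harmonic} of the chain, of type $\ell\in\ZZ^{j+1}$ and order $R$, if
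\[
|\ell|\le R,\qquad\Big|m-\sum\ell_ip_i\Big|\le R\kk,\qquad\Big|E-\sum\ell_i|p_i|^2\Big|\le RG .
\]
Its \emph{charge} is $\sum\ell_i$. Orders will always be bounded independently of $\kk$. Since the scales are widely separated, $m$ determines $\ell$. In particular, $m=0$ forces $\ell=0$.

\begin{lemma}\label{lem:chain}
Every chain has the following properties.
\begin{itemize}
\item[(i)] If $(n,|n|^2)$ is a harmonic of charge $1$ and type $\ell$, then $n=p_i$ and $\ell=e_i$ for some $i$.
\item[(ii)] If $p\ne p'$ belong to the chain and $\eta\in\ZZ^2$ is a primitive vector orthogonal to $p-p'$, then $|\eta|^2$ does not divide $\eta\cdot p$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $i$ be the largest index with $\ell_i\ne0$, and write $n=\ell_ip_i+\xi$ with $\xi=\OO(L_{i-1})$. Then $(\ell_i^2-\ell_i)|p_i|^2+2\ell_i\,p_i\cdot\xi=\OO(L_{i-1}^2)$. Hence $\ell_i=1$, and $\xi=0$ by \eqref{eq:dioph}.

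(ii) Since $\eta\cdot p=\eta\cdot p'$, we may assume $p=p_i$ and $p'=p_{i'}$ with $i'<i$. The same equality and \eqref{eq:dioph} force $|\eta|>L_{i-1}^3>|p'|$. Thus $|\eta\cdot p'|<|\eta|^2$. Also $\eta\cdot p'\ne0$, because a primitive vector orthogonal to $p'$ is not longer than $p'$.
\end{proof}

A chain is \emph{good} if there are no points $a,b,a'\in\ZZ^2$ outside it, with $a'\ne a$, such that
\[
(a+b,\,|a|^2+|b|^2)\qquad\text{and}\qquad(a'-a,\,|a'|^2-|a|^2)
\]
are harmonics of order $2D$ and of charges $2$ and $0$ respectively. The empty chain is good, since it has no harmonic of charge $2$. The next lemma is the arithmetic core of the proof.

\begin{lemma}\label{lem:add}
Let $S'=\{p_0,\dots,p_{j-1}\}$ be a good chain, $0\le j\le J+1$. Put $L=L_j$ and $Q=\prod_{i<i'<j}|p_i-p_{i'}|^2$. Then $S'\cup\{q\}$ is a good chain for all $q\in Q\ZZ^2$ with $C_0^{-1}L\le|q|\le C_0L$, with at most $L^{1.9}$ exceptions.
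\end{lemma}

\begin{proof}
Put $\rho=L_{j-1}$, so that $\rho\le L^{1/A}$. Call $\xi\in\ZZ^2$ \emph{short} if $0<|\xi|\le\rho^3$. Condition \eqref{eq:dioph} excludes $\OO(\rho^6L^{7/4})$ points $q$. For the other points,
\begin{equation}\label{eq:short}
|q\cdot x|\ge L^{3/4}\quad\text{whenever $x\in\ZZ^2\setminus\{0\}$ is parallel to a short vector.}
\end{equation}
Suppose that $S'\cup\{q\}$ is not good. Then there are $a,b,a'\notin S'\cup\{q\}$, with $a'\ne a$, such that
\begin{align}
a+b&=\nu q+m,&|a|^2+|b|^2&=\nu|q|^2+E,\label{eq:pair}\\
a'-a&=\nu'q+m',&|a'|^2-|a|^2&=\nu'|q|^2+E'.\label{eq:link}
\end{align}
Here $\nu,\nu'$ are bounded integers, and $(m,E)$, $(m',E')$ are harmonics of $S'$ of charges $2-\nu$ and $-\nu'$. We have $m,m'=\OO(\rho)$ and $E,E'=\OO(\rho^2)$, so there are $\OO(\rho^8)$ choices of these data. We fix one choice and show that it allows only $\OO(\rho^2L\log L)$ values of $q$. This will prove the lemma.

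The inequality $|a+b|^2\le2|a|^2+2|b|^2$ gives $\nu\in\{0,1,2\}$, and $a=\OO(L)$. If $\nu'\ne0$, then \eqref{eq:link} gives
\begin{equation}\label{eq:angle}
a\cdot q=\tfrac12(1-\nu')|q|^2+\OO(\rho L).
\end{equation}
We record the exact form of \eqref{eq:link} in three cases:
\begin{align}
\nu'=0:&\quad 2a\cdot m'=E'-|m'|^2,&&m'\ne0;\label{eq:l0}\\
\nu'=1:&\quad 2q\cdot y=E'+|m'|^2-2y\cdot m',&&y:=a+m'=a'-q\ne0;\label{eq:l1}\\
\nu'=-1:&\quad 2q\cdot x=2x\cdot m'+|m'|^2-E',&&x:=a-q\ne0.\label{eq:l2}
\end{align}

\emph{Case $\nu=0$.} Here $a=\OO(\rho)$. Since $S'$ is good, $\nu'\ne0$, and then $\nu'=1$ by \eqref{eq:angle}. Now $y$ is short, and \eqref{eq:l1} contradicts \eqref{eq:short}.

\emph{Case $\nu=2$.} With $x=a-q$, equation \eqref{eq:pair} reads
\begin{equation}\label{eq:p2}
2q\cdot m=E-|x|^2-|m-x|^2 .
\end{equation}
Hence $x=\OO(\sqrt{\rho L})$, and $\nu'\in\{0,-1\}$ by \eqref{eq:angle}. If $\nu'=0$, then \eqref{eq:l0} gives $q\cdot m'=\OO(\rho^2\sqrt L)$, contrary to \eqref{eq:short}. If $\nu'=-1$, then \eqref{eq:l2} and \eqref{eq:short} show that $x$ is not parallel to a short vector. It follows that $m\ne0$, since otherwise $x=\OO(\rho)$ by \eqref{eq:p2}. So $x$ and $m$ are linearly independent, and \eqref{eq:l2}, \eqref{eq:p2} determine $q$ from $x$. This leaves $\OO(\rho L)$ values of $q$.

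\emph{Case $\nu=1$.} Equation \eqref{eq:pair} reads
\begin{equation}\label{eq:p1}
2(a-m)\cdot(a-q)=E_0,\qquad E_0:=E-|m|^2 .
\end{equation}
Thus $a\cdot q=|a|^2+\OO(\rho L)$. As $|a|^2\le|q|^2+\OO(\rho^2)$, \eqref{eq:angle} leaves $\nu'\in\{-1,0,1\}$.

If $\nu'=-1$, then \eqref{eq:l2} and \eqref{eq:p1} give $2|x|^2+2x\cdot(m'-m)=\OO(\rho^2)$. So $x=\OO(\rho)$, and \eqref{eq:l2} contradicts \eqref{eq:short}.

If $\nu'=1$, put $\xi=m+m'$, so that $a-m=y-\xi$. Equations \eqref{eq:l1} and \eqref{eq:p1} express $q\cdot y$ and $q\cdot\xi$ in terms of $y$, and they give
\[
-q\cdot\xi=|y|^2+\OO(\rho|y|+\rho^2).
\]
Hence $y=\OO(\sqrt{\rho L})$. By \eqref{eq:l1} and \eqref{eq:short}, $y$ is not parallel to a short vector. As before, $\xi\ne0$ and $y,\xi$ are linearly independent. So $y$ determines $q$, which leaves $\OO(\rho L)$ values.

If $\nu'=0$, put $z=a-m=q-b\ne0$. By \eqref{eq:l0}, $z$ lies on the line
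\[
2z\cdot m'=E_1,\qquad E_1:=E'+|m|^2-|m+m'|^2=\OO(\rho^2).
\]
Suppose first that $E_1\ne0$. Then the greatest common divisor of the entries of $z$ is $\OO(\rho^2)$. For given $z$, equation \eqref{eq:p1} puts $q$ on a line orthogonal to $z$. This line contains $\OO(1+\rho^2L/|z|)$ lattice points of size $\OO(L)$. Summing over the lattice points $z$ of a line with $1\le|z|\le CL$ gives $\OO(\rho^2L\log L)$ values of $q$.

Suppose finally that $E_1=0$. Then $z=t\eta$, where $t\in\ZZ\setminus\{0\}$ and $\eta=\OO(\rho)$ is primitive and orthogonal to $m'$. Equation \eqref{eq:p1} becomes
\[
2t\big(t|\eta|^2+\eta\cdot m-\eta\cdot q\big)=E_0 .
\]
If $E_0\ne0$, both factors on the left are $\OO(\rho^2)$. Then $\eta\cdot q=\OO(\rho^4)$, contrary to \eqref{eq:short}. If $E_0=0$, then $(m,|m|^2)=(m,E)$ and $(m+m',|m+m'|^2)=(m+m',E+E')$ are harmonics of $S'$ of charge $1$. By Lemma \ref{lem:chain}(i), $m$ and $m+m'$ are distinct points of $S'$. Hence $|\eta|^2$ divides $Q$, and so it divides $\eta\cdot q$. The last equation shows that it divides $\eta\cdot m$, contrary to Lemma \ref{lem:chain}(ii).
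\end{proof}

\subsection{End of the proof}
\emph{Choice of $S$.} For $1\le j\le J$, let $\mathbf e_j$ be a unit vector orthogonal to $x^*_{\sigma_j}$. Let $\mathbf e_0$ be a unit vector orthogonal to none of the $x^*_\sigma$. For $A$ large, the disc $|q-L_j\mathbf e_j|\le\kk^{-5}L_j$ contains more than $L_j^{1.9}$ points of the lattice $Q\ZZ^2$ of Lemma \ref{lem:add}. We choose $p_0,\dots,p_J$ successively in these discs so that $S$ is a good chain. From now on $Q$ refers to the whole of $S$.

\emph{Choice of $\La$.} The direction of $p_j-p_0$ is $\mathbf e_j+\OO(\kk^{-5})$. By Lemma \ref{lem:generic}(c), there is a realization $x'=x^*+\OO(\kk^{-5})$ such that
\[
\frac{x'_{\sigma_j}}{|x'_{\sigma_j}|}\cdot\frac{p_j-p_0}{|p_j-p_0|}=\theta\kk^{-5j}\qquad(1\le j\le J).
\]
Approximate its first generation by rational points, and its numbers $\zeta$ by rational points of the unit circle. This gives a rational realization $x''=x'+\OO(\theta^2)$ with a common denominator $Q'\le C\theta^{-c_1}$, where $c_1$ depends only on $\Sigma$. We put
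\[
n_\sigma=Y_1Q'x''_\sigma+Y_2,\qquad Y_1,Y_2\in Q\,\ZZ[i],\quad|Y_1Q'-M|\le\theta^2M,\quad|Y_2|\le\theta^2M,
\]
and $n^{(j)}=n_{\sigma_j}$. This is a realization in $Q\ZZ^2$, and
\begin{equation}\label{eq:close}
n_\sigma/M=x'_\sigma+\OO(\theta^2)=x^*_\sigma+\OO(\kk^{-5}).
\end{equation}
For $A$ large there are at least $M^{3.99}$ choices of $(Y_1,Y_2)$. We impose two conditions on them.

First, $S\cup\{n_\sigma\}$ must be a good chain for every $\sigma$. By Lemma \ref{lem:add}, this excludes $\OO(M^{3.9})$ choices.

Second, no two distinct points of $\La$ may form a \emph{bad pair}. We call $(n,n')$ bad if there are $a,b\in\ZZ^2$, $a'\in\ZZ^2\setminus\{n'\}$, signs $\eps,\nu,\nu'\in\{\pm1\}$, and harmonics $(m,E),(m',E')$ of $S$ of order $D$, such that
\begin{align*}
a+b&=\nu n+m,&|a|^2+|b|^2&=\nu|n|^2+E,\\
a+\eps a'&=\nu'n'+m',&|a|^2+\eps|a'|^2&=\nu'|n'|^2+E'.
\end{align*}
To count the bad pairs of size $\OO(M)$, fix $n$, the signs and the harmonics. The first line prescribes $a+b$ and $|a-b|^2$. We recall the divisor bound \cite[Theorem 338]{HW}: for every $\delta>0$,
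\begin{equation}\label{eq:divisor}
\#\{x\in\ZZ^2:|x|^2=R\}\le C_\delta(1+R)^\delta .
\end{equation}
It leaves $\OO(M^{0.01})$ values of $a$. With $z=\eps(m'-a)$, the second line gives
\[
a'=\eps\nu'n'+z,\qquad|\eps\nu'n'+z|^2-\eps\nu'|n'|^2=\eps(E'-|a|^2).
\]
If $\eps\nu'=-1$, this puts $n'$ on a circle. If $\eps\nu'=1$, it puts $n'$ on a line, because $z=a'-n'\ne0$. In both cases there are $\OO(M)$ values of $n'$. So there are $\OO(M^{3.1})$ bad pairs. For $\sigma\ne\sigma'$ the map $(Y_1,Y_2)\mapsto(n_\sigma,n_{\sigma'})$ is injective. Thus the second condition excludes $\OO(M^{3.1})$ choices, and both conditions can be met.

\emph{Properties $1_\La$ and $2_\La$.} Property $1_\La$ and the estimate for $\vartheta_j$ follow from \eqref{eq:close} and Lemma \ref{lem:generic}(a). Let $n$ and $\xi$ be as in $2_\La$. If $\al=0$, Lemma \ref{lem:generic}(d) gives $|n\cdot\xi|\ge M(c\kk^{-2}-C\kk^{-4})$. Otherwise let $j$ be the largest index with $\al_j\ne0$. If $j=0$ or $n\ne n^{(j)}$, then $|n\cdot p_j|\ge cML_j$, and hence $|n\cdot\xi|\ge cML_j$. If $n=n^{(j)}$, put $\xi'=\xi-\al_j(p_j-p_0)$. Either $\xi'=0$, or one of the previous cases applies to $\xi'$. Since $n\cdot(\xi-\xi')=\OO(\theta L_JM)$, the claim follows.

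\emph{Property $3_\La$.} Single out one factor of the monomial, namely the normal one if there is one. After conjugation, it is $\ol{v_n}$. Let $\ell$ be the type of the product of the other factors. Its entries add up to $1$, and
\[
n=\sum_{m\in S\cup\La}\ell_m\,m+\OO(\kk),\qquad|n|^2=\sum_{m\in S\cup\La}\ell_m|m|^2+\OO(G).
\]
Let $\ell'$ be the restriction of $\ell$ to $\La$. By \eqref{eq:close}, $F_{\ell'}(x^*)=\OO(\kk^{-5})$. There are finitely many possible $\ell'$, so $F_{\ell'}(x^*)=0$. By Lemma \ref{lem:generic}(b), after subtracting an element of $\LL$ the vector $\ell$ is supported in one of the chains $S\cup\{n_\sigma\}$. Lemma \ref{lem:chain}(i) now gives $n\in S\cup\La$ and $\ell-e_n\in\LL$.

\emph{Property $4_\La$.} Consider two strong monomials, of types $\ell$ and $\ell'$. Let the first have normal part $\ol{v_a}\,\ol{v_b}$, and the second $\ol{v_a}\,v_{a'}$ or $\ol{v_a}\,\ol{v_{a'}}$. They cannot involve two different points of $\La$, since these would form a bad pair. So both types are supported in one good chain $S\cup\{n_\sigma\}$, and $(a+b,|a|^2+|b|^2)$ is a harmonic of charge $2$.

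In the first alternative, $(a'-a,|a'|^2-|a|^2)$ is a harmonic of charge $0$ and type $-\ell'$. Goodness gives $a'=a$, and then $\ell'=0$. In the second, $(a'-b,|a'|^2-|b|^2)$ is a harmonic of charge $0$, type $\ell'-\ell$ and order $2D$. Goodness, with $a$ and $b$ exchanged, gives $a'=b$, and then $\ell'=\ell$. \qed

\section{Tuning the frequencies: proof of Theorem \ref{thm:tuning}}\label{sec:tuning}
The expansion \eqref{eq:twist} is much too rough for the modes of $\La$. Rather than follow their frequencies through the normal form, we recover them from the original equation.

\begin{lemma}\label{lem:shift}
Let $0<I_j\le C\beta^2$ for all $j$. There is a number $W_0(I)$, independent of $n\in\La$, such that $\delta_n:=\Omega_n(I)-|n|^2-W_0(I)$ satisfies
\begin{align*}
\delta_{n^{(j)}}&=\frac{2I_0I_j}{(\theta M\vartheta_j)^2}\big(1+\OO(1/G)\big)+\OO(L_J^3M^{-2}),\\
\delta_n&=\OO(L_J^3M^{-2})\qquad\text{if $n$ is not marked.}
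\end{align*}
\end{lemma}

\begin{proof}
Fix $n\in\La$. For $\varphi\in\TT^{J+1}$ and $\eps\in\CC$ with $|\eps|\le\frac12$, let
\[
v=\sum_j\sqrt{I_j}\,e^{i\varphi_j}e^{ip_j\cdot x}+\eps e^{in\cdot x}.
\]
With $\Psi$ from Theorem \ref{thm:NF}(iii), expand
\[
\Psi(v)=U+\eps e^{in\cdot x}f+\ol\eps e^{-in\cdot x}\tilde f+\OO(|\eps|^2).
\]
The functions $U,f,\tilde f$ are combinations of the exponentials $e^{i(\al\cdot\varphi+\xi\cdot x)}$ with $|\al|\le D$ and $|\xi-\sum\al_jp_j|\le D\kk$. All functions below are of this form with $10D$ in place of $D$. For them, $\xi$ determines $\al$. We write $\|\cdot\|$ for the sum of the moduli of the coefficients, and $\langle\cdot\rangle$ for the mean in $(\varphi,x)$. Then $\|U\|\le C\beta$ and $\|f-1\|+\|\tilde f\|\le C/G$. Put
\[
W_0=\langle V_\kk+2|U|^2\rangle,\qquad W=V_\kk+2|U|^2-W_0 .
\]
These are real and do not depend on $n$.

A nonzero element of $\LL$ has $|\ell|>2$, because the points of $\La$ are distinct. So by $3_\La$, up to terms of order $|\eps|^2$, the vector field $X_{\DD+\ZZZ}$ at $v$ is $\dot\varphi=-\omega$, $\dot\eps=-i\Omega_n\eps$, where $\omega_j=\Omega_{p_j}(I)$. The expression in Theorem \ref{thm:NF}(iii) is a polynomial of bounded degree in $(\eps,\ol\eps)$, so its coefficients obey the same bound. Taking the coefficients of $\eps$ and $\ol\eps$, we get
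\begin{align*}
(\Omega_n-|n|^2-i\omega\cdot\pa_\varphi+2in\cdot\nabla+\Delta)f&=(W_0+W)f+U^2\ol{\tilde f}+\OO(M^{-2}),\\
(-\Omega_n-|n|^2-i\omega\cdot\pa_\varphi-2in\cdot\nabla+\Delta)\tilde f&=(W_0+W)\tilde f+U^2\ol f+\OO(M^{-2}).
\end{align*}
The errors are measured in $\|\cdot\|$. We used that they have $\OO(\kk^2)$ coefficients and that $G^{-K}\le M^{-40}$.

The symbol on the left of the second equation has size $M^2$, so $\|\tilde f\|\le CM^{-2}$. Write $f/\langle f\rangle=1+\psi$. The first equation becomes
\begin{equation}\label{eq:psi}
\sL\psi+\delta_n(1+\psi)=W(1+\psi)+\OO(M^{-2}),
\end{equation}
where $\sL=\sL_0-i\omega\cdot\pa_\varphi+\Delta$ and $\sL_0=2in\cdot\nabla$. The symbol of $\sL$ is $\al\cdot\omega-2n\cdot\xi-|\xi|^2$. By $2_\La$ we have $|n\cdot\xi|\ge\theta^2M$ for $\xi\ne0$, while $|\al\cdot\omega|+|\xi|^2\le CL_J^2$.

Let $\OO_*(M^{-l})$ stand for $\OO(\theta^{-10}M^{-l})$. On our functions of zero mean,
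\[
\|\sL^{-1}\|+\|\sL_0^{-1}\|\le C\theta^{-2}M^{-1},\qquad\|\sL^{-1}-\sL_0^{-1}\|\le C\theta^{-5}M^{-2}.
\]
Since $\delta_n=\OO(1)$ by \eqref{eq:twist}, equation \eqref{eq:psi} gives $\|\psi\|\le C\theta^{-2}M^{-1}$. Its mean gives
\begin{equation}\label{eq:mean}
\delta_n=\langle W\psi\rangle+\OO(M^{-2})=\OO(\theta^{-2}M^{-1}).
\end{equation}
Put $g=\sL_0^{-1}W$. Then $\psi=g+\OO(\theta^{-5}M^{-2})$. As $\sL_0$ is a derivation, $Wg=\frac12\sL_0(g^2)$. Substituting once more in \eqref{eq:psi}, we find
\[
\psi=\sL^{-1}W+\tfrac12\big(g^2-\langle g^2\rangle\big)+\OO_*(M^{-3}).
\]
Now $\langle Wg^2\rangle=\frac13\langle\sL_0(g^3)\rangle=0$, and $\OO_*(M^{-3})=\OO(M^{-2})$. So \eqref{eq:mean} gives $\delta_n=\langle W\sL^{-1}W\rangle+\OO(M^{-2})$. Averaging the terms $(\al,\xi)$ and $(-\al,-\xi)$, we obtain
\begin{equation}\label{eq:shift}
\delta_n=\sum_{\xi\ne0}|W_{\al,\xi}|^2\frac{|\xi|^2}{(2n\cdot\xi-\al\cdot\omega)^2-|\xi|^4}+\OO(M^{-2}).
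\end{equation}
Each denominator equals $(2n\cdot\xi)^2(1+\OO(1/G))$.

The terms with $|n\cdot\xi|\ge c\kk^{-2}M$ add up to $\OO(\kk^4L_J^2M^{-2})$. By $2_\La$, other terms occur only if $n=n^{(j)}$. They have $\xi=t(p_j-p_0)$ and $\al=t(e_j-e_0)$ with $t\in\ZZ\setminus\{0\}$, and for them $|\xi|^2/(2n\cdot\xi)^2=(2\theta M\vartheta_j)^{-2}$. The coefficient $W_{\al,\xi}$ then comes only from $2|U|^2$, and each of its monomials is divisible by $(I_0I_j)^{|t|/2}$. Since $[\Psi-\mathrm{Id}]\le C/G$, it equals $2\sqrt{I_0I_j}\,(1+\OO(1/G))$ for $t=\pm1$, and it is $\OO(I_0I_j)$ for $|t|\ge2$. Inserting this in \eqref{eq:shift} proves the lemma.
\end{proof}

Put $\gamma_0=\beta^2$ and $\gamma_j=\beta^2\vartheta_j^2\asymp\beta^2\kk^{-10j}$. We look for $I^*$ of the form
\[
I_0=\tau\gamma_0,\qquad I_j=\tau\gamma_jy_j\quad(1\le j\le J),\qquad\tau\in[1,2],\quad y\in[\tfrac12,2]^J .
\]
We first choose $\tau$, with (ii) in view, and then $y$, to obtain (i).

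There are $\OO(1)$ types and $\OO(\kk^2)$ momenta of admissible monomials. Given these, the condition $d_a=0$ prescribes $a+a^*$ and $|a-a^*|^2=\OO(M^2)$. As $M$ is a fixed power of $\kk$, \eqref{eq:divisor} shows that at most $\kk^3$ modes $a\in\PP$ have $d_a=0$. For each of them, $\Gamma_a=\sum_j\ell(a)_{p_j}\gamma_j$ satisfies $|\Gamma_a|\ge\frac12\gamma_{j(a)}$. The inequality
\begin{equation}\label{eq:tau}
|\Delta_a(0)+\tau\Gamma_a|\ge\kk^{-4}|\Gamma_a|
\end{equation}
fails only for $\tau$ in an interval of length $2\kk^{-4}$. We fix $\tau\in[1,2]$ such that it holds for all these $a$.

Let $\delta^*=2\tau^2\beta^4/(\theta M)^2$. By \eqref{eq:scales}, $L_J^3M^{-2}\le\delta^*/G$. Lemma \ref{lem:shift} therefore gives
\[
\delta_{n^{(j)}}=\delta^*\big(y_j+\OO(1/G)\big),\qquad\delta_n=\OO(\delta^*/G)\quad\text{for unmarked }n .
\]
Consider a family with marked child $n^{(j)}$ and marked parent $n^{(j')}$. The terms $|n|^2+W_0$ cancel in its resonance relation, which takes the form
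\[
y_j-y_{j'}=\eta_j(y),
\]
with $\eta_j$ continuous and $\OO(1/G)$. We add the equations $y_j=1$ for the marked points of the first generation. The linear part of this system is triangular with unit diagonal. So the system can be written as $y=(1,\dots,1)+\tilde\eta(y)$, with $\tilde\eta$ continuous and $\OO(1/G)$. Brouwer's theorem gives a solution, and it satisfies $y_j=1+\OO(1/G)$. This defines $I^*$ and proves (i).

Finally, the entries of $\ell(a)$ add up to $2$, so \eqref{eq:twist} gives
\[
\Delta_a(I^*)=\Delta_a(0)+\tau\Gamma_a+\OO(\beta^2/G),\qquad\Delta_a(0)=d_a+\OO(1/G).
\]
If the integer $d_a$ is not zero, then $|\Delta_a(I^*)|\ge\frac12$. If $d_a=0$, we use \eqref{eq:tau} and $\beta^2/G\le C\kk^{-10}\gamma_J$. This proves (ii). \qed

\section{Proof of the Approximation Theorem \ref{thm:approx}}\label{sec:approx}
In this section $\Omega_n$ and $\Delta_a$ are evaluated at $I^*$. Let $v=\Phi^{-1}(u)$, let $z$ be its restriction to the normal modes, and put $\tilde w_\sigma=r^{-1}e^{i\Omega_{n_\sigma}t}v_{n_\sigma}$. We work on the largest interval $[0,T^*]\subset[0,T]$ on which
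\begin{equation}\label{eq:boot}
|I(t)-I^*|\le r^{10},\qquad\|z(t)\|_{H^2}\le r^{10},\qquad|\tilde w(t)-w(r^2t)|\le1 .
\end{equation}
On it, $\|v\|_{\ell^1}\le C\beta$ and $\|v\|_{H^2}\le CM^2$. We shall improve the three bounds in \eqref{eq:boot}, which implies $T^*=T$. Recall that $\kk\le M\le1/r$.

Consider the terms of $X_\ZZZ$ with $i$ normal factors and $l$ factors in $\La$. By Young's inequality, their sum is $\OO(M^2r^l\|z\|_{H^2}^i)$ in $H^2$. If $i\ge1$, it is also $\OO(r^l\|z\|_{H^2}^{i-1}\|z\|_{\ell^2})$ in $\ell^2$. In particular, the monomials of $\ZZZ$ with more than $30$ factors in $\La$ contribute $\OO(r^{25})$ to the vector field in $H^2$. So does $\RRR$, by Theorem \ref{thm:NF}(ii). By $3_\La$, none of the other monomials has exactly one normal factor. We split their sum as
\[
\ZZZ^{(0)}+\ZZZ^{(2)}+\ZZZ^{(3)},
\]
according to whether there are no, two, or at least three normal factors.

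\medskip
\emph{The modes in $S$ and $\La$.} Up to $\OO(r^{20})$, these modes follow the Hamiltonian $\DD+\ZZZ^{(0)}$. By $3_\La$ all monomials of $\ZZZ^{(0)}$ have type in $\LL$. So $\ZZZ^{(0)}$ depends on the tuning modes only through $I$, and it has even degree in the modes of $\La$. Its terms of degree two in these modes are of the form $I^\al|v_n|^2$. It follows that $\dot I=\OO(r^{20})$, whence $|I(t)-I^*|\le Cr^{18}$, and that
\begin{equation}\label{eq:rot}
i\dot v_{p_j}=\Omega_{p_j}v_{p_j}+\OO\big(r^2\sqrt{I_j^*}\big),\qquad i\dot v_n=\Omega_nv_n+\OO(r^3)\quad(n\in\La).
\end{equation}

Up to coefficients of size $\OO(1/G)$, the part of $\ZZZ^{(0)}$ of degree four in $\La$ is the sum of the terms of $\GG$ over the rectangles of $\La$, the degenerate ones included. By $1_\La$, this is the Hamiltonian of \eqref{eq:model}. By Theorem \ref{thm:tuning}(i), it is invariant under the rotation $v_n\mapsto e^{i\Omega_nt}v_n$. Hence, as a function of $r^2t\in[0,T_0]$, $\tilde w$ solves \eqref{eq:model} with an error $\OO(1/G)$. Gronwall's inequality gives
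\begin{equation}\label{eq:wclose}
|\tilde w(t)-w(r^2t)|\le C/G .
\end{equation}

\medskip
\emph{The normal modes in $\ell^2$.} The strong monomials with normal part $\ol{z_a}z_{a'}$ form a Hermitian form in $z$. By $4_\La$, this form does not couple a mode of $\PP$ to any other mode. Note that $\PP$ is finite and that $a\mapsto a^*$ is an involution of $\PP$. The equation for $z$ is therefore
\begin{equation}\label{eq:z}
\begin{aligned}
i\dot z_a&=\Omega_az_a+g_a(t)\,\ol{z_{a^*}}+\mathcal F_a,&&a\in\PP,\\
i\dot z_a&=(\mathcal A(t)z)_a+\mathcal F_a,&&a\notin\PP,
\end{aligned}
\end{equation}
where $\mathcal A(t)$ is a symmetric operator acting on the normal modes outside $\PP$, and
\[
\|\mathcal F\|_{\ell^2}\le Cr^2\|z\|_{\ell^2}+Cr^{25}.
\]
The term $\mathcal F$ contains $\RRR$, all monomials that are not strong, and the error made by replacing $I(t)$ with $I^*$ in the coefficients. Moreover $g_a=g_{a^*}=c_av^{\ell(a)}$ with constants $c_a=\OO(1)$. Here $v^\ell$ is the product of $v_n^{\ell_n}$ for $\ell_n>0$ and of $\ol{v_n}^{\,-\ell_n}$ for $\ell_n<0$.

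With $\ell=\ell(a)$, put
\[
\hat g_a=|c_a|\prod_j(I_j^*)^{|\ell_{p_j}|/2}\prod_{n\in\La}r^{|\ell_n|}.
\]
By \eqref{eq:rot}, $|g_a|\le C\hat g_a$ and $i\dot g_a=\big(\sum\ell_n\Omega_n\big)g_a+\OO(r^2\hat g_a)$. We claim that
\begin{equation}\label{eq:elliptic}
\hat g_a\le C\kk^{-1}|\Delta_a| .
\end{equation}
If $d_a\ne0$, this is clear, since $|\Delta_a|\ge\frac12$ and $\hat g_a\le C\beta^2$. Let $d_a=0$ and $j=j(a)$. By Theorem \ref{thm:tuning}(ii), it suffices to show that $\hat g_a\le C\kk^{-5}I_j^*$.
\begin{itemize}
\item If $\ell\ne2e_{p_j}$, then $\ell$ involves $p_j$ and also a later tuning mode or a mode of $\La$. The amplitude of that mode is $\OO(\kk^{-5}\sqrt{I_j^*})$, which gives the bound.
\item If $\ell=2e_{p_j}$, then $a+a^*\ne2p_j$, since otherwise $d_a=2|a-p_j|^2\neq0$. So the monomial does not occur in $\GG$, and $c_a=\OO(1/G)$ by Theorem \ref{thm:NF}(i).
\end{itemize}
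This proves \eqref{eq:elliptic}.

Let $\Pi_a=\ol{g_a}\,z_az_{a^*}$. If we omit $\mathcal F$ and the error in $\dot g_a$, then \eqref{eq:z} gives
\[
\frac{d}{dt}\|z\|_{\ell^2}^2=-2\sum_{a\in\PP}\operatorname{Im}\Pi_a,\qquad
i\dot\Pi_a=\Delta_a\Pi_a+|g_a|^2\big(|z_a|^2+|z_{a^*}|^2\big).
\]
The last term is real, so $\frac d{dt}\operatorname{Re}\Pi_a=\Delta_a\operatorname{Im}\Pi_a$. Consequently only the omitted terms contribute to the derivative of
\[
\mathcal Q=\|z\|_{\ell^2}^2+2\sum_{a\in\PP}\frac{\operatorname{Re}\Pi_a}{\Delta_a}.
\]
By \eqref{eq:elliptic} and the Cauchy--Schwarz inequality,
\[
\mathcal Q\asymp\|z\|_{\ell^2}^2,\qquad|\dot{\mathcal Q}|\le Cr^2\mathcal Q+Cr^{25}\mathcal Q^{1/2}.
\]
Since $z(0)=0$ and $T=T_0r^{-2}$, we conclude that $\|z(t)\|_{\ell^2}\le Cr^{23}$.

\medskip
\emph{The normal modes in $H^2$.} Here we use that the monomials of $\ZZZ^{(2)}$ are resonant. If the normal part is $\ol{z_a}z_{a'}$, then $|a|^2-|a'|^2=\OO(M^2)$. Such a monomial enters the derivative of $\|z\|_{H^2}^2$ with the factor
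\[
\big|\langle a\rangle^4-\langle a'\rangle^4\big|\le CM^2\big(\langle a\rangle^2+\langle a'\rangle^2\big).
\]
If the normal part is $z_az_b$ or its conjugate, then $a,b=\OO(M)$. So $\ZZZ^{(2)}$ contributes at most $CM^2\|z\|_{H^2}\|z\|_{\ell^2}$ to this derivative. Adding $\ZZZ^{(3)}$ and the remainder, we get
\[
\frac d{dt}\|z\|_{H^2}^2\le C\big(M^2\|z\|_{\ell^2}+M^2\|z\|_{H^2}^2+r^{25}\big)\|z\|_{H^2}\le Cr^{18}\|z\|_{H^2}.
\]
Hence $\|z(t)\|_{H^2}\le Cr^{16}$.

All three bounds in \eqref{eq:boot} have been improved, so $T^*=T$. Estimate \eqref{eq:wclose} is the assertion of Theorem \ref{thm:approx}. \qed

\end{document}
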